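\documentclass[11pt]{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\myso}{\mathfrak{so}}
\newcommand{\mysl}{\mathfrak{sl}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fs}{F_{\mathrm{sep}}}
\newcommand{\Fa}{F_{\mathrm{alg}}}
\newcommand{\adj}{\mathrm{ad}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
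\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}

\begin{document}

\title{Springer's theorem for Freudenthal triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $56$-dimensional Freudenthal triple system over a field $F$ of
characteristic $\ne2,3$ has an automorphism group of type $E_7$ and a Rost
invariant in degree~$3$ Galois cohomology.  We prove that the invariant
determines the Tits index of the group over $F$ itself.  In particular, it
decides whether the system has a strictly regular element and whether the
quartic form has a zero.  This question of Rost and Springer had been answered
only up to extensions of odd degree.  We also prove that a flag variety of such
a group has a rational point whenever it has a zero-cycle of degree~$1$, and
that the same holds for every cominuscule flag variety over every field.
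\end{abstract}
\maketitle

\section{Introduction}

The $56$-dimensional Freudenthal triple systems over a field $F$ are the twisted
forms of the minuscule representation of $E_7$, taken with its bilinear and
quartic forms.  Over an algebraically closed field there is just one, and its
vectors fall, up to scalars, into five orbits.  Over a general field the first
thing to ask about a triple system is which of these orbits have rational
points.  The smallest nonzero orbit consists of the strictly regular elements,
and it has a rational point exactly when the system can be built from an Albert
algebra.  At the other extreme are the systems whose quartic form is anisotropic.

These systems have been examined axiomatically (\cite{brown}, \cite{ferrar}),
through structurable algebras (\cite{garstruct}), through their automorphism
groups (\cite{springerE7}) and, by Helenius, inside the Lie algebra $E_8$
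(\cite{helenius}).  Rost and Springer independently asked how the parabolic
subgroups of the automorphism group are related to the Rost invariant.
Garibaldi, Petrov and Semenov (\cite{GPS}, \S10) answered this using Chow
motives, and Geldhauser, Henke and Zhykhovich (\cite{GHZ}) recently sharpened the
answer.  Motives produce zero-cycles, however, and so these results give a
parabolic subgroup only over an unspecified extension of odd degree.  To return
to $F$ one needs an analogue for $E_7$ of Springer's theorem on quadratic forms
(\cite{springer52}).

In this paper we prove that analogue and obtain the answer over $F$.  Write the
Rost invariant of a triple system as $r=r_2+r_3$, where $4r_2=3r_3=0$.  Our main
result (Theorem~\ref{tmain}) is that the Tits index of the automorphism group is
given by Table~\ref{tabindex}.  There a \emph{linked sum} is a class of the form
$(a)(b)(c)+(a)(d)(e)$ in $H^3(F,\Z/2)$.

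\begin{table}[ht!]\centering
\begin{tabular}{|l|c|c|c|}
\hline
Rost invariant&Circled&Strictly regular&Quartic\\
&vertices&elements&form\\
\hline
$r=0$&all&yes&isotropic\\
$r$ a nonzero symbol&$1,6,7$&yes&isotropic\\
$r_2$ a symbol, $r_3\ne0$&$7$&yes&isotropic\\
$r$ a linked sum, not a symbol&$1$&no&isotropic\\
anything else&none&no&anisotropic\\
\hline
\end{tabular}
\vskip6pt
\caption{The Tits index from the Rost invariant}\label{tabindex}
\end{table}

After collecting the known results that we use (Section~\ref{secprelim}), we
prove that a cominuscule flag variety with a zero-cycle of degree~$1$ has a
rational point (Section~\ref{seccomin}).  This holds for all semisimple groups
over all fields.  It contains Springer's theorem and the hyperbolicity theorem of
Bayer-Fluckiger and Lenstra (\cite{BL}), and for $E_7$ it shows that the
existence of strictly regular elements descends along extensions of odd degree.

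Vertex $1$ of $E_7$ is not cominuscule, and it occupies the next three sections.
We show that the property of being a linked sum descends along extensions of odd
degree (Section~\ref{seclinked}), prove a structure theorem for hermitian forms
of rank~$8$ (Section~\ref{secherm}), and use it to find an isotropic subgroup of
type $A_7$ in the automorphism group (Section~\ref{secquad}).

Section~\ref{secindex} contains the main theorem and the statement that every
flag variety of the automorphism group with a zero-cycle of degree~$1$ has a
rational point.  In Section~\ref{secquartic} we determine when the quartic form
has a zero and which square classes it represents.  We also show that an
anisotropic quartic form can acquire a zero over a cubic extension, so the
extension cannot simply be deleted from the earlier isotropy criterion.  The
final section settles the question about zero-cycles for all strongly inner
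simple groups: the answer is positive in every type except $E_8$.  Groups of
type $E_7$ with nontrivial Tits algebra are not treated here.

Several of our arguments have classical models.  Torsors over the projective
line take the place of the polynomials in Springer's proof, in the spirit of
Gille's norm principle (\cite{gille97}); the same modifications of bundles
underlie the symmetries of quantum cohomology in \cite{belkale}.
Lemma~\ref{ldivide} adapts Pfister's analysis of $12$-dimensional forms
(\cite{pfister}), and Lemma~\ref{lreal} borrows from the Lanczos method of linear
algebra.  The torus in Lemma~\ref{lA7} is a standard tool for groups split by a
quadratic extension (see, for example, \cite{chernousov}).

\section{Preliminaries}\label{secprelim}

Except in Section~\ref{seccomin}, $F$ is a field of characteristic $\ne2,3$.  We
write $\Fs$ and $\Fa$ for a separable and an algebraic closure.  Simple roots are
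numbered as in \cite{bourbaki}.

We follow \cite{lam} for quadratic forms, except that
$\pf{a_1,\ldots,a_n}$ denotes $\gen{1,-a_1}\otimes\cdots\otimes\gen{1,-a_n}$.
The signed discriminant is written $\disc$, and $I^n$ is the $n$th power of the
fundamental ideal of the Witt ring.  The Arason invariant
$e_3\colon I^3\to H^3(F,\Z/2)$ has kernel $I^4$ (\cite{MS}).  A \emph{symbol} is
a class $(a)(b)(c)$, possibly zero.  We need the following facts.
\begin{enumerate}
\item[(Q1)] An anisotropic form that becomes hyperbolic over the function field
of an anisotropic Pfister form $\pi$, or of a neighbor of $\pi$, is divisible by
$\pi$ (\cite{lam}, \S X.4).
\item[(Q2)] The $12$-dimensional forms in $I^3$ are the products
$\pf a\otimes\gamma$ with $\gamma\in I^2$ of dimension~$6$ (\cite{pfister}).
Their Arason invariants are thus exactly the linked sums.
\item[(Q3)] A nonzero anisotropic form in $I^4$ has dimension $16$ or at least
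$24$ (\cite{hoffmann98}).
\item[(Q4)] Two $12$-dimensional forms in $I^3$ with the same Arason invariant
are similar (\cite{hoffmann99}; for isotropic forms use Lemma~\ref{ltwelve}
below).
\item[(Q5)] An anisotropic skew-hermitian form over a quaternion division algebra
stays anisotropic over the function field of the associated conic (\cite{PSS}).
\end{enumerate}

\begin{lem}\label{ltwelve}
Let $\psi\in I^3$ have dimension $12$.  If $e_3(\psi)=e_3(\pi)$ for a $3$-fold
Pfister form $\pi$, then $\psi$ is Witt equivalent to a scalar multiple of $\pi$.
In particular, $\psi$ is isotropic.
\end{lem}
\begin{proof}
Over any field where $\pi$ is hyperbolic, $\psi$ lies in $I^4$ and is hyperbolic
by (Q3).  This settles the case where $\pi$ is hyperbolic over $F$.  Otherwise
the anisotropic part of $\psi$ is nonzero and divisible by $\pi$, by (Q1), so it
has dimension~$8$.
\end{proof}

Let $V_0$ be the grade $1$ part of the split Lie algebra $E_8$, with the quartic
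form $q$ and the skew-symmetric form $\gen{-,-}$ of \cite{helenius}.  Its
automorphism group is the split simply connected group $E_7$ (\cite{helenius},
\S10; \cite{springerE7}).  By a \emph{triple system} we mean an $F$-form $V$ of
$V_0$.  Triple systems are classified by $H^1(F,E_7)$, and the groups $G=\Aut(V)$
are the simply connected groups of type $E_7$ with trivial Tits algebra.

For a set $\Theta$ of vertices, let $X_\Theta$ be the corresponding flag variety
of $G$, labeled so that $X_1,\ldots,X_7$ parametrize maximal parabolic subgroups.
Let $\Theta(V)$ be the set of circled vertices in the Tits index of $G$.  Then
$X_\Theta(F)\ne\emptyset$ if and only if $\Theta\subseteq\Theta(V)$.

The triple product is defined by $\gen{w,xyz}=q(w,x,y,z)$, and a nonzero $x\in V$
is \emph{strictly regular} if $xxV\subseteq Fx$.  The strictly regular lines form
the closed orbit $X_7\subset\PP(V)$ (\cite{helenius}, \S\S4,12).  Thus $V$ has a
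strictly regular element if and only if $7\in\Theta(V)$.

The Rost invariant of $V$ is a class $r(V)=r_2(V)+r_3(V)$ in
\[
H^3(F,\mu_{12}^{\otimes2})=H^3(F,\mu_4^{\otimes2})\oplus H^3(F,\mu_3^{\otimes2}).
\]
The $2$-torsion subgroup of this group is identified with $H^3(F,\Z/2)$.  In
particular, the statement that $r(V)$ is a linked sum includes the statement that
$r_3(V)=0$.  We use the following properties; for general background see
\cite{GMS} and \cite{KMRT}, \S31.B.
\begin{enumerate}
\item[(R1)] If $r(V)=0$, then $V\cong V_0$ (\cite{garrost}, \cite{chernousov}).
\item[(R2)] If $V'$ is the twist of $V$ by $\eta\in H^1(F,G)$, then $r(V')-r(V)$
is the Rost invariant of $\eta$ (\cite{gille00}, Lemme~7).  If $\eta$ comes from
the simply connected cover of a simple subgroup that is generated by root
subgroups over $\Fs$, then its Rost invariant can be computed in that cover.
\item[(R3)] The set $\Theta(V)$ is $\emptyset$, $\{1\}$, $\{7\}$, $\{1,6,7\}$ or
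the set of all vertices (\cite{tits66}, \cite{tits71}).  The last case occurs
only for $V_0$.
\item[(R4)] If $1\in\Theta(V)$, then $V$ comes from $H^1(F,\Spin_{12})$.  The
semisimple part of the Levi subgroup is $\Spin(\psi)$ for a $12$-dimensional
$\psi\in I^3$, and $r(V)=e_3(\psi)$.  We have $\Theta(V)=\{1\}$ if and only if
$\psi$ is anisotropic.
\item[(R5)] We have $7\in\Theta(V)$ if and only if $V$ is isomorphic to the
system $V(J)=F\oplus J\oplus J\oplus F$ of an Albert algebra $J$.  In that case
$r_2(V)=f_3(J)$, which is a symbol, and $r_3(V)=\pm g_3(J)$.  Moreover,
$\Theta(V)=\{7\}$ if and only if $J$ is a division algebra, that is, if and only
if $r_3(V)\ne0$.
\end{enumerate}
The last two statements come from reducing the structure group to a Levi
subgroup; see \cite{garstruct}, \cite{garrost}, \cite{springerE7} and
\cite{KMRT}, \S40.

Finally, on a smooth variety the greatest common divisor of the degrees of the
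closed points can be computed from the points with separable residue field
(\cite{GLL}, Theorem~9.2).

\section{Cominuscule varieties}\label{seccomin}

In this section $F$ is any field and $G$ is any adjoint semisimple group
over~$F$.  Let $\pi_1(G)$ be the quotient of the coweight lattice by the coroot
lattice.  Each cocharacter $\mu$ of $G$ has a class $[\mu]\in\pi_1(G)$, which
depends only on its conjugacy class.

Let $\omega$ be a dominant minuscule coweight, so that
$\gen{\beta,\omega}\in\{0,\pm1\}$ for every root $\beta$.  Assume that $\omega$
is fixed by the action of the Galois group on the Dynkin diagram.  The parabolic
subgroups $P(\lambda)$ with $\lambda$ conjugate to $\omega$ then form a
projective variety $X$ over $F$, a \emph{cominuscule variety}.

\begin{lem}\label{lcochar}
The variety $X$ has an $F$-point if and only if $G$ has a cocharacter defined
over $F$ whose class is $[\omega]$.  In that case the cocharacter can be chosen
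conjugate to $\omega$.
\end{lem}
\begin{proof}
Let $P\in X(F)$ and let $L$ be a Levi $F$-subgroup of $P$.  Since $G$ is adjoint,
exactly one cocharacter of the center of $L$ has weight~$1$ on the Lie algebra of
the unipotent radical of $P$.  It is conjugate to $\omega$, and by uniqueness it
is defined over $F$.

For the converse, let $S$ be a maximal split torus.  Every $F$-cocharacter is
conjugate to a cocharacter of $S$.  Among the cocharacters of $S$ of class
$[\omega]$, choose $\mu$ of least length, for an inner product invariant under
the relative Weyl group.

Let $a$ be a relative root such that $2a$ is not a relative root.  The coroot
$a^\vee$ is the restriction to the diagonal torus of a homomorphism $\SL_2\to G$
(\cite{boreltits}, Th\'eor\`eme~7.2).  This homomorphism lifts to the simply
connected cover, so $[a^\vee]=0$.  Since
\[
|\mu-a^\vee|^2=|\mu|^2-(\gen{a,\mu}-1)\,|a^\vee|^2,
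\]
the choice of $\mu$ gives $\gen{a,\mu}\le1$.  Every absolute root $\beta$
restricts on $S$ to $0$, to such an $a$, or to $a/2$.  Hence
$\gen{\beta,\mu}\in\{0,\pm1\}$ for all $\beta$.  A class in $\pi_1(G)$ contains
only one dominant coweight with this property (\cite{bourbaki}, \S VI.2.3).  Thus
$\mu$ is conjugate to $\omega$, and $P(\mu)\in X(F)$.
\end{proof}

For an $F$-cocharacter $\mu$, let $\mathcal E_\mu$ be the $G$-torsor over
$\PP^1_F$ induced from $\mathcal O(1)$ by~$\mu$.  We use Gille's form of the
theorem of Grothendieck and Harder: every $G$-torsor over $\PP^1_F$ that is
trivial on a nonempty open set is isomorphic to some $\mathcal E_\mu$
(\cite{gille02}, Th\'eor\`eme~3.8).

We also recall the degree of a $G$-torsor over $\PP^1_{\Fa}$.  Over $\Fa$, let
$T$ be a maximal torus of $G$, let $T^\scn\subset G^\scn$ be its preimage in the
simply connected cover, and let $Z$ be the center of $G^\scn$.  Put
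$\widetilde G=(G^\scn\times T^\scn)/Z$, with $Z$ embedded diagonally.  This is a
central extension of $G$ by $T^\scn$, and the second projection is a homomorphism
$\delta\colon\widetilde G\to T$.  By Tsen's theorem a $G$-torsor lifts to
$\widetilde G$, and two lifts differ by a $T^\scn$-torsor.  Applying $\delta$ to
a lift gives a $T$-torsor, whose degree is a coweight.  The class of this
coweight in $\pi_1(G)$ is independent of the lift; it is the \emph{degree} of the
torsor.  Each cocharacter $\mu$ of $T$ has the lift $(\mu,\mu)$, whose image
under $\delta$ is $\mu$.  Therefore $\mathcal E_\mu$ has degree $[\mu]$.

\begin{lem}\label{lnorm}
If $X$ has a point over a separable extension $E$ of degree $n$, then $G$ has an
$F$-cocharacter of class $n[\omega]$.
\end{lem}
\begin{proof}
Write $E=F[t]/(p)$, and regard $p$ as a closed point of $\PP^1_F$.  Its completed
local ring is isomorphic to $E[[p]]$ as an $F$-algebra.  By Lemma~\ref{lcochar}
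there is an $E$-cocharacter $\lambda$ conjugate to $\omega$.  Glue the trivial
torsors over $\PP^1_F\setminus\{p\}$ and over $E[[p]]$ by means of
$\lambda(p)\in G(E((p)))$.  We take the direction of gluing for which the same
construction with the identity cocharacter of $\Gm$ gives $\mathcal O(n)$.  Call
the result $\mathcal E$.

Over $\Fa$ the point $p$ splits into $n$ points.  At each of them the gluing
element is the value, at a uniformizer, of a Galois conjugate of $\lambda$.
Since $\omega$ is fixed by the Galois group, each of these cocharacters is
conjugate to $\omega$, and so it has a lift to $\widetilde G$ whose image under
$\delta$ is $\omega$.  Gluing with the lifts shows that $\mathcal E$ has degree
$n[\omega]$.  By Gille's theorem $\mathcal E\cong\mathcal E_\mu$ for an
$F$-cocharacter $\mu$, and then $[\mu]=n[\omega]$.
\end{proof}

\begin{thm}\label{tcomin}
Let $m$ be the order of $[\omega]$ in $\pi_1(G)$.  If $X$ has a zero-cycle of
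degree prime to $m$, then $X(F)\ne\emptyset$.
\end{thm}
\begin{proof}
The classes of the $F$-cocharacters form a subgroup of $\pi_1(G)$, namely the
image of the cocharacter lattice of a maximal split torus.  By Lemma~\ref{lnorm}
this subgroup contains $n[\omega]$ whenever $n$ is the degree of a separable
closed point of $X$.  The greatest common divisor of these degrees is prime to
$m$, so the subgroup contains $[\omega]$.  Now apply Lemma~\ref{lcochar}.
\end{proof}

In type $E_7$ the coweight $\omega_7^\vee$ is minuscule and $m=2$.  This gives the
following result.

\begin{cor}\label{csr}
A triple system that has a strictly regular element over an extension of odd
degree has one over $F$.\qed
\end{cor}

\section{Linked sums}\label{seclinked}

\begin{prop}\label{plinked}
Let $r\in H^3(F,\Z/2)$ and let $E/F$ have odd degree $n$.  If $r_E$ is a linked
sum, then so is $r$.
\end{prop}
\begin{proof}
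A purely inseparable extension changes neither the Galois group nor the group of
square classes, so we may assume that $E/F$ is separable.  By (Q2),
$r_E=e_3(\psi)$ for a $12$-dimensional $\psi\in I^3$ over $E$.  We first scale
$\psi$ so that its two extensions to $E\otimes_FE$ are isometric.  Statements
about forms over an \'etale algebra are to be read factor by factor.  Subscripts
indicate the tensor factors into which an object is mapped.

The forms $\psi_1$ and $\psi_2$ over $E\otimes E$ have the same Arason invariant.
By (Q4), $\psi_1\cong u\psi_2$ for some unit $u$.  It follows that
$u_{12}u_{23}u_{13}$ is a similarity factor of $\psi_1$ over
$E\otimes E\otimes E$.  Take the norm with respect to the third factor.  By
Scharlau's norm principle (\cite{lam}, \S VII.4), $u^nv_2v_1$ is a similarity
factor of $\psi_1$ over $E\otimes E$, where $v\in E^\times$ is the norm of $u$
with respect to the second factor.  As $n$ is odd,
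\[
v_1\psi_1\cong v_2u\psi_1\cong v_2\psi_2.
\]
After replacing $\psi$ by $v\psi$, we thus have $\psi_1\cong\psi_2$.

Since $E/F$ is simple of odd degree, there is a linear form $s\colon E\to F$
whose transfer satisfies $s_*\gen1=\gen1$ in the Witt ring (\cite{lam},
\S VII.2).  By base change and Frobenius reciprocity, in the Witt ring of $E$ we
have
\[
(s_*\psi)_E=(1\otimes s)_*\psi_2=(1\otimes s)_*\psi_1
=\psi\cdot(s_*\gen1)_E=\psi .
\]
Let $\chi$ be the anisotropic part of $s_*\psi$.  By Springer's theorem $\chi_E$
is anisotropic, so $\dim\chi\le12$.  Transfers preserve $I^3$, so $\chi\in I^3$.
Finally $e_3(\chi)=r$, since the two classes agree over $E$.  By (Q2), $r$ is a
linked sum.
\end{proof}

\section{Hermitian forms of rank $8$}\label{secherm}

In this section $K=F(i)$ is a quadratic field extension with $i^2=a$.  Hermitian
forms are nondegenerate forms over $K/F$, linear in the second variable.  Such a
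form $f$ gives a quadratic form $q_f(x)=f(x,x)$ over $F$.  By Jacobson's theorem
(\cite{scharlau}, \S10.1), $f$ is determined by $q_f$.

A quadratic form $\varphi$ over $F$ is a \emph{real form} of $f$ if
$f\cong\varphi\otimes K$.  Any diagonalization of $f$ provides one, and
$q_f\cong\pf a\otimes\varphi$.  Multiplying a diagonal entry of $\varphi$ by a
norm from $K$ gives another real form.  We have $q_f\in I^3$ if and only if $f$
has even rank and $\disc\varphi$ is a norm from $K$.  In that case $f$ has a real
form in $I^2$.

If $f$ has rank $8$, the Clifford algebra of such a real form can have index~$8$.
Our aim is to show that index at most $4$ can be achieved whenever the Arason
invariant of $q_f$ permits it.

\begin{prop}\label{pherm}
Let $h$ be a hermitian form of rank $8$ with $q_h\in I^3$.  Suppose that
$q_h\equiv\pf a\otimes\gamma\pmod{I^4}$ for some $6$-dimensional $\gamma\in I^2$.
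Then $h$ has a real form $\varphi\in I^2$ whose Clifford algebra has index at
most $4$.
\end{prop}

The proof requires three lemmas.  For $b\in F^\times$, let $F_b$ be the function
field of the conic of the quaternion algebra $(a,b)=K\oplus Kj$.  Here $j^2=b$
and $jz=\bar zj$ for $z\in K$.  This algebra is a division algebra exactly when
the hermitian form $\gen{1,-b}$ is anisotropic.

\begin{lem}\label{lbinary}
Suppose that $(a,b)$ is a division algebra.  If $f$ is anisotropic and $q_f$ is
isotropic over $F_b$, then $f$ has a subform similar to $\gen{1,-b}$.
\end{lem}
\begin{proof}
Let $\gen{c_1,\ldots,c_n}$ be a real form of $f$.  Consider the skew-hermitian
form $\gen{c_1i,\ldots,c_ni}$ over $(a,b)$.  Over $F_b$ it corresponds by Morita
equivalence to a quadratic form similar to $\pf a\otimes\gen{c_1,\ldots,c_n}$,
which is isotropic.  By (Q5) it has an isotropic vector $x+yj$ with $x,y\in K^n$.
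Its value on this vector is
\[
i\bigl(f(x,x)+bf(y,y)\bigr)+2if(x,y)j .
\]
Hence $f(x,y)=0$ and $f(x,x)=-bf(y,y)$.  As $f$ is anisotropic, both $x$ and $y$
are nonzero, and they span the required subform.
\end{proof}

\begin{lem}\label{ldivide}
Let $f$ be a nonzero anisotropic hermitian form of rank at most $12$ with
$q_f\in I^4$.  Then $f$ has rank $8$ or $12$, and $q_f$ is divisible by
$\pf{a,b}$ for some $b\in F^\times$.
\end{lem}
\begin{proof}
The rank is given by (Q3).  By (Q1), it is enough to find a division algebra
$(a,b)$ such that $q_f$ is hyperbolic over $F_b$.  Diagonalizing, write
$f=c\gen{1,-d}\perp e$.  Over $F_d$ the forms $q_f$ and $q_e$ are Witt equivalent.
If $f$ has rank $8$, then $q_e$ has dimension $12$, so it is hyperbolic over
$F_d$ by (Q3), and we take $b=d$.

Suppose that $f$ has rank $12$.  Then $q_e$ has dimension $20$, so it is
isotropic over $F_d$ by (Q3).  By Lemma~\ref{lbinary}, $f=f_1\perp e'$, where
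$f_1=\gen{c,c'}\otimes\gen{1,-d}$ and $e'$ has rank $8$.  The form $q_{f_1}$ is
similar to a $3$-fold Pfister form, so $q_{e'}$ is in $I^3$ and its Arason
invariant is a symbol.

Now write $e'=c''\gen{1,-d'}\perp e''$.  Over $F_{d'}$ the $12$-dimensional form
$q_{e''}$ is Witt equivalent to $q_{e'}$, so it is isotropic by
Lemma~\ref{ltwelve}.  Applying Lemma~\ref{lbinary} again gives
$e'=f_2\perp f_3$, where $f_2$ has rank $4$ and is a multiple of $\gen{1,-d'}$.
Thus $f=f_1\perp f_2\perp f_3$, and each $q_{f_k}$ is an $8$-dimensional form in
$I^3$.  It is therefore similar to a Pfister form $\pi_k$, and
\begin{equation}\label{eqthree}
e_3(\pi_1)+e_3(\pi_2)+e_3(\pi_3)=0.
\end{equation}

For $k=1,2$, choose a form $\gen1\perp t_k$ similar to $f_k$.  The
$12$-dimensional form $q_{t_1}\perp-q_{t_2}$ is Witt equivalent to
$\pi_1\perp-\pi_2$.  By \eqref{eqthree} and Lemma~\ref{ltwelve} it is isotropic.
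Since $t_1$ and $t_2$ are anisotropic, they represent a common value $-b\ne0$.
Then $\pf{a,b}$ is an anisotropic subform of both $\pi_1$ and $\pi_2$, so these
two forms are hyperbolic over $F_b$.  By \eqref{eqthree} the same is true of
$\pi_3$, and hence of~$q_f$.
\end{proof}

\begin{lem}\label{lreal}
Let $f$ be as in Lemma~\ref{ldivide}, and suppose that $f=f'\perp f''$ with
$0\le\rk f'<\rk f''$.  Then $f'$ and $f''$ have real forms $\varphi'$ and
$\varphi''$ such that $\varphi'\perp\varphi''\in I^3$.
\end{lem}
\begin{proof}
By Lemma~\ref{ldivide}, $q_f\cong\pf{a,b}\otimes\gen{c_1,\ldots,c_m}$ with $m=4$
or $6$, and $D=(a,b)$ is a division algebra.  By Jacobson's theorem we may take
the underlying space of $f$ to be $U=D^m$, and $f$ to be the $K$-component of the
$D$-valued form $\sum c_k\bar x_ky_k$.  Put $Jx=xj$.  The operator $J$ is
antilinear over $K$, it has square $b$, and it satisfies
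\begin{equation}\label{eqskew}
f(Jx,y)=-\overline{f(x,Jy)}.
\end{equation}
Taking $y=x$ shows that $f(x,Jx)=0$.

Call an $F$-subspace of $U$ \emph{real} if $f(x,y)\in F$ for all $x,y$ in it.
Since $f$ is anisotropic, a real subspace has an orthogonal basis, which is
linearly independent over $K$.  Thus a real subspace carries a real form of the
restriction of $f$ to its $K$-span.

Let $W\subset U$ be the subspace carrying $f'$; it has dimension less than $m$
over~$K$.  Let $J_W\colon W\to W$ be $J$ followed by orthogonal projection.  It
is antilinear and also satisfies \eqref{eqskew}.  For $x\in W$, repeated use of
\eqref{eqskew} turns $f(J_W^kx,J_W^lx)$, up to sign and conjugation, into
$f(y,y)$ or $f(y,J_Wy)$ for some $y$.  Both of these lie in $F$.  Hence the
vectors $J_W^kx$ span a real subspace.  Its $K$-span is stable under $J_W$, and
by \eqref{eqskew} so is the orthogonal complement of that span in $W$.  By
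induction, $W$ is the $K$-span of a real subspace $W_0$ that is stable
under~$J_W$.

For $x,y\in W_0$ we have $f(x,Jy)=f(x,J_Wy)\in F$ and $f(Jx,Jy)=-bf(x,y)\in F$.
Therefore $W_0+JW_0$ is real.  Its $K$-span is the $D$-subspace generated by $W$,
which is not all of $U$ since $\dim_KW<m$.  Let $y_1,\ldots,y_s$ be an orthogonal
$D$-basis of the orthogonal complement, so $s\ge1$, and put
\[
U_0=W_0+JW_0+\sum_{k=1}^s(Fy_k+FJy_k).
\]
This subspace is real, is stable under $J$, and spans $U$ over $K$.

On $U_0$ the operator $J$ is skew-adjoint with square $b$.  Thus $U_0$ is an
orthogonal sum of $m$ planes $Fx+FJx$, and its quadratic form is
$\pf b\otimes\tau$ for an $m$-dimensional diagonal form $\tau$ with last entry
$f(y_s,y_s)$.  Since $m$ is even,
\[
\pf{a,b,\disc\tau}\equiv\pf{a,b}\otimes\tau\cong q_f\equiv0\pmod{I^4}.
\]
Hence $\disc\tau$ is the reduced norm of some $z\in D^\times$.  Replace $y_s$ by
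$y_sz$.  This leaves $W_0$ unchanged and makes $\disc\tau$ trivial, so the form
on $U_0$ is now in $I^3$.  We take $\varphi'$ and $\varphi''$ to be its
restrictions to $W_0$ and to the orthogonal complement of $W_0$ in $U_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pherm}]
A form in $I^2$ of dimension at most $6$ has a Clifford algebra of index at most
$4$.  It is thus enough to find a real form of $h$ that is congruent to such a
form modulo $I^3$.  If $h$ is isotropic, we split off a hyperbolic plane and
choose a real form in $I^2$ for the rest.

Suppose that $h$ is anisotropic, and let $g$ be the anisotropic part of
$\gamma\otimes K$.  If $g\ne0$, scale it so that $g$ and $h$ represent a common
nonzero value; this does not change $q_g$ modulo $I^4$.  Splitting off a common
subform $c$ of largest rank, write
\[
h=c\perp h',\qquad g=c\perp g'.
\]
Then $f=-g'\perp h'$ is anisotropic of rank at most $12$, with $q_f\in I^4$ and
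$\rk g'<\rk h'$.  By Lemma~\ref{lreal}, $g'$ and $h'$ have real forms $\gamma'$
and $\varphi'$ that are congruent modulo $I^3$.

We can choose a real form $\kappa$ of $c$ with $\kappa\perp\gamma'\in I^2$.
Indeed, if $g=0$ there is nothing to do.  Otherwise $c\ne0$ and $q_g\in I^3$, so
we may adjust one diagonal entry of $\kappa$ by a norm.  Now
$\varphi=\kappa\perp\varphi'$ is a real form of $h$.  It is congruent modulo
$I^3$ to $\kappa\perp\gamma'$, which has dimension at most $6$.
\end{proof}

\section{Systems split by a quadratic extension}\label{secquad}

In this section $F$ is infinite, $V$ is a triple system split by the quadratic
field extension $K=F(\sqrt a)$, and $G=\Aut(V)$.  Let $S$ be the torus of elements
of norm~$1$ in $K$.

\begin{lem}\label{lA7}
There is an involution $\iota\in G^\adj(F)$ with the following properties.
\begin{enumerate}
\item[$(a)$] The fixed subgroup $G^\iota$ has simply connected cover $\SU(h)$,
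where $h$ is a hermitian form of rank $8$ with $q_h\in I^3$ and $e_3(q_h)=r(V)$.
\item[$(b)$] Let $G'$ be a twist of $G$ by a cocycle with values in
$\{1,\iota\}$.  If $G'$ has trivial Tits algebra, then $G'\cong G$.
\end{enumerate}
\end{lem}
\begin{proof}
The Weil restriction of the variety of Borel subgroups of $G_K$ is rational over
$F$.  Hence there is a Borel subgroup $B$ of $G_K$ opposite to its conjugate
$\bar B$.  The torus $T=B\cap\bar B$ is defined over $F$ and split by $K$.
Conjugation sends positive roots to negative roots.  As $E_7$ has no diagram
automorphism, it acts on the characters of $T$ as $-1$.  Thus every coweight
defines an $F$-homomorphism $S\to T^\adj$.  Take the one given by
$\lambda=\omega_2^\vee$, and put $\iota=\lambda(-1)$.

The roots in which $\alpha_2$ has even coefficient form a system of type $A_7$.
So $G^\iota$ has type $A_7$, and over $\Fs$
\begin{equation}\label{eqA7}
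\Lie(G)=\mysl_8\oplus\Lambda^4,\qquad V=\Lambda^2\oplus\Lambda^6,
\end{equation}
where $\Lambda^k$ is the $k$th exterior power of the standard representation.
The group $G^\iota$ is split by $K$.  It is of outer type, because $-1$ is not in
the Weyl group of $A_7$.  Its simply connected cover is therefore $\SU(h)$ for a
hermitian form $h$ of rank~$8$.

By \eqref{eqA7}, the representation $\Lambda^4$ is defined over $F$.  Its Tits
algebra is the discriminant algebra of $h$, which is Brauer equivalent to
$(a,\disc\varphi)$ for any real form $\varphi$ (\cite{KMRT}, \S\S10,27).  This
algebra is thus split, and $q_h\in I^3$.  It follows that the hyperbolic form is
the twist of $h$ by a class $\eta\in H^1(F,\SU(h))$, and the Rost invariant of
$\eta$ is $e_3(q_h)$ (\cite{KMRT}, \S31.B).  The twist of $G$ by $\eta$ contains
a split torus of rank $4$, so it is split by (R3).  Now (R2) gives
$r(V)+e_3(q_h)=0$, which proves $(a)$.

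For $(b)$, let $\xi\in H^1(F,S)$ be the class of the cocycle, regarded as taking
values in $\{\pm1\}\subset S$.  The coweight $\lambda$ is not in the coroot
lattice, but $2\lambda$ is.  Hence the pullback along $\lambda$ of the isogeny
$T\to T^\adj$ is the squaring map of $S$, and its kernel is identified with the
center $\mu_2$ of $G$.  We obtain an exact sequence
\[
H^1(F,S)\xrightarrow{\ 2\ }H^1(F,S)\xrightarrow{\ \partial\ }H^2(F,\mu_2),
\]
in which $\partial\xi$ is the difference of the Tits classes of $G'$ and $G$
(\cite{KMRT}, \S31.A).  Since $H^1(F,S)$ is killed by $2$, the map $\partial$ is
injective.  If $G'$ has trivial Tits algebra, then $\xi=0$, and so $G'\cong G$.
\end{proof}

A real form of $h$ determines a second subgroup of type $A_7$.  The Klein four
group behind this is well known over algebraically closed fields; we need its
elements to be rational.

\begin{lem}\label{lklein}
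Let $\varphi\in I^2$ be a real form of $h$.  There is an involution
$\theta\in G^\adj(F)$ that commutes with $\iota$ and with the image of
$\SO(\varphi)\subset\SU(h)$, such that $G^\theta$ has type $A_7$ and $\iota$ acts
on $G^\theta$ by an outer automorphism.
\end{lem}
\begin{proof}
We first work over $\Fs$.  Choose an orthonormal basis for $\varphi$, and let
$T'$ be the corresponding diagonal torus of $G^\iota$.  It is a maximal torus of
$G$.  Let $\theta$ be a Chevalley involution of $G$ that inverts $T'$.  It
commutes with $\iota$, which is an element of order $2$ in the image of $T'$.  On
$\SL_8$ it induces the inverse transpose followed by conjugation by a diagonal
matrix.  After conjugating $\theta$ by an element of $T'$, we may assume that it
induces the inverse transpose itself.  It then centralizes the image of
$\SO(\varphi)$.

Since $\theta$ inverts $T'$ and exchanges opposite root spaces, its fixed space
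in $\Lie(G)$ has dimension $63$.  The three classes of involutions of $E_7$ have
fixed groups of types $A_7$, $D_6\times A_1$ and $E_6\times\Gm$, of dimensions
$63$, $69$ and $79$.  Thus $G^\theta$ has type $A_7$.  The fixed algebra of
$\iota$ in $\Lie(G^\theta)$ is $\myso(\varphi)$, of dimension $28$.  An inner
involution of $\mysl_8$ fixes a subalgebra of dimension at least $31$, so $\iota$
is outer on $G^\theta$.

It remains to show that $\theta$ is defined over $F$.  Under $\SO(\varphi)$, the
first decomposition in \eqref{eqA7} refines to
\[
\Lie(G)=\myso(\varphi)\oplus M\oplus\Lambda_+\oplus\Lambda_-.
\]
Here $M$ consists of the symmetric matrices of trace zero, and $\Lambda_\pm$ are
the two halves of $\Lambda^4$.  The four summands are irreducible and pairwise
nonisomorphic, of dimensions $28,35,35,35$.  Hence $\theta$ acts on each by a
sign.  As $\disc\varphi$ is trivial, $\SO(\varphi)$ is of inner type, so each
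summand is stable under the Galois group.  Therefore $\theta$ is defined over
$F$.
\end{proof}

\begin{prop}\label{pisotropic}
If $r(V)=(a)(b)(c)+(a)(d)(e)$ for some $b,c,d,e\in F^\times$, then $G$ is
isotropic.
\end{prop}
\begin{proof}
Let $\iota$ and $h$ be as in Lemma~\ref{lA7}.  The hypothesis of
Proposition~\ref{pherm} holds, with $\gamma$ an Albert form of
$(b,c)\otimes(d,e)$.  So $h$ has a real form $\varphi\in I^2$ whose Clifford
algebra has index at most $4$.  Let $\theta$ be as in Lemma~\ref{lklein}.

The Galois group acts on the Dynkin diagram of $G^\theta$ through a homomorphism
to $\Z/2$.  Regard this homomorphism as a cocycle with values in $\{1,\iota\}$,
and let $L\subset G'$ be the corresponding twists of $G^\theta\subset G$.  Since
$\iota$ is outer on $G^\theta$, the group $L$ is of inner type.  Its simply
connected cover is $\SL_1(A)$ for a central simple algebra $A$ of degree $8$.

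The twist does not affect the image of $\SO(\varphi)$, so there is a homomorphism
$\Spin(\varphi)\to\SL_1(A)$ with central kernel.  Over $\Fs$ it is the vector
representation or a half-spin representation.  Hence $A$ is split or is Brauer
equivalent to the Clifford algebra of $\varphi$.  In either case $A$ has index at
most $4$ and exponent at most $2$.

The bound on the index shows that $L$ is isotropic, and so is $G'$.  The
$56$-dimensional representation of $G'$ restricts to $L$ as
$\Lambda^2\oplus\Lambda^6$, so its Tits algebra is Brauer equivalent to
$A^{\otimes2}$, which is split.  By Lemma~\ref{lA7}$(b)$, $G\cong G'$.
\end{proof}

\section{Characterization of the Tits index}\label{secindex}

We can now establish the first three columns of Table~\ref{tabindex}.  They follow
from (R1), (R3) and the next theorem.

\begin{thm}\label{tmain}
Let $V$ be a triple system over $F$.
\begin{enumerate}
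\item[$(a)$] Vertex $1$ is circled if and only if $r(V)$ is a linked sum.
\item[$(b)$] Vertex $7$ is circled if and only if $r_2(V)$ is a symbol.
\end{enumerate}
Thus $r_2(V)$ is a symbol if and only if $V$ has a strictly regular element, and
if and only if $V\cong V(J)$ for an Albert algebra $J$ over $F$.
\end{thm}
\begin{proof}
The two conditions are necessary by (R4), (Q2) and (R5).

Suppose that $r(V)=(a)(b)(c)+(a)(d)(e)$.  If this class is zero, then $V$ is split
by (R1).  Otherwise $F$ is infinite and $a$ is not a square.  By (R1), $V$ is
split by $F(\sqrt a)$, so $\Theta(V)\ne\emptyset$ by
Proposition~\ref{pisotropic}.  Since $r_3(V)=0$, (R5) shows that
$\Theta(V)\ne\{7\}$.  Hence $1\in\Theta(V)$ by (R3), which proves $(a)$.

Now suppose that $r_2(V)$ is a symbol.  Choose a finite Galois extension that
splits $V$, and let $E$ be the fixed field of a Sylow $2$-subgroup of its Galois
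group.  Then $E/F$ has odd degree and $r_3(V_E)=0$.  So $r(V_E)$ is a symbol, and
$1\in\Theta(V_E)$ by $(a)$.  The form $\psi$ given by (R4) is isotropic by
Lemma~\ref{ltwelve}.  Hence $\Theta(V_E)\ne\{1\}$, and $7\in\Theta(V_E)$ by (R3).
By Corollary~\ref{csr}, $7\in\Theta(V)$.
\end{proof}

\begin{thm}\label{tspringer}
Let $V$ be a triple system over $F$.  If a flag variety $X_\Theta$ of $\Aut(V)$
has a zero-cycle of degree $1$, then it has an $F$-point.
\end{thm}
\begin{proof}
The variety has a point over an extension $E$ of odd degree and a point over an
extension $E'$ of degree prime to $3$.  The case $\Theta=\emptyset$ is trivial,
and the case $\Theta=\{7\}$ is Corollary~\ref{csr}.

In every other case, (R3) shows that vertex $1$ is circled over both $E$ and
$E'$, so $r(V)$ becomes a linked sum over both.  Restriction and corestriction
give $r_3(V)=0$ and $2r_2(V)=0$.  By Proposition~\ref{plinked}, $r(V)$ is a linked
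sum, so $1\in\Theta(V)$ by Theorem~\ref{tmain}.  This settles the case
$\Theta=\{1\}$.

If $\Theta\ne\{1\}$, then vertex $7$ is also circled over $E$, and hence over $F$
by Corollary~\ref{csr}.  Thus $\Theta(V)\supseteq\{1,6,7\}$.  Finally, if $\Theta$
is not contained in $\{1,6,7\}$, then $V_E$ is split.  In that case $r(V)=0$, and
$V$ is split by (R1).
\end{proof}

According to Corollary~4.2 of the preprint \cite{GHZ}, a sum of two arbitrary
symbols in $H^3(F,\Z/2)$ that is the Rost invariant of $V$ forces $\Aut(V)$ to be
isotropic over an extension of odd degree.  By Proposition~\ref{plinked} such a
class is then a linked sum.  So ``linked sum'' may be replaced by ``sum of two
symbols'' in Theorem~\ref{tmain}$(a)$.  We do not use this below.

We record two consequences for the classification of triple systems.

\begin{cor}\label{codd}
The following conditions on a triple system $V$ are equivalent:
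\begin{itemize}
\item $3r(V)=0$;
\item $V$ is split by an extension of odd degree;
\item $V$ is split by an extension of degree $1$ or $3$;
\item $V\cong V(J)$ for a first Tits construction $J$.
\end{itemize}
\end{cor}
\begin{proof}
If $3r(V)=0$, then $r_2(V)=0$.  By Theorem~\ref{tmain}, $V\cong V(J)$ with
$f_3(J)=0$, and such a $J$ is a first Tits construction (\cite{KMRT},
Proposition~40.5).  Each of the other conditions implies the one before it.
\end{proof}

\begin{cor}\label{cclass}
If $V$ and $V'$ have the same Rost invariant and it is a linked sum, then
$\Aut(V)\cong\Aut(V')$.
\end{cor}
\begin{proof}
By Theorem~\ref{tmain}, vertex $1$ is circled for both groups.  The two forms
given by (R4) are similar by (Q4).  The groups therefore have the same Tits index
and isomorphic anisotropic kernels, compatibly with the labeling of the vertices;
the diagram automorphism of $D_6$ is realized over $F$ by a reflection.  By
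Tits's classification theorem (\cite{tits66}, Theorem~2), they are isomorphic.
\end{proof}

\section{Zeros and values of the quartic form}\label{secquartic}

The next result gives the last column of Table~\ref{tabindex}.

\begin{thm}\label{tzero}
The quartic form of $V$ has a nontrivial zero if and only if $\Aut(V)$ is
isotropic, that is, if and only if $r_2(V)$ is a symbol or $r(V)$ is a linked
sum.
\end{thm}
\begin{proof}
The last two conditions are equivalent by Theorem~\ref{tmain} and (R3).  If
$\Aut(V)$ contains $\Gm$, then $q$ vanishes on every weight vector of nonzero
weight.

Conversely, suppose that $x\ne0$ and $q(x)=0$.  Identify $V\otimes\Fa$ with the
grade~$1$ part of $E_8$, and let $\beta_1,\ldots,\beta_4$ be mutually orthogonal
roots of grade~$1$.  By \cite{helenius}, \S8, a scalar multiple of $x$ is
conjugate under $E_7$ to $x_{\beta_1}+\cdots+x_{\beta_k}$ with $k\le3$.  The
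cocharacter $\beta_1^\vee+\beta_2^\vee+\beta_3^\vee-3\beta_4^\vee$ is orthogonal
to the highest root of $E_8$, so it lies in $E_7$.  It has weight $2$ on this
vector.  Hence $x$ is unstable.

By Kempf's theorem (\cite{kempf}), $\Aut(V)$ has a nontrivial cocharacter over
the perfect closure of $F$.  The condition on the Rost invariant thus holds over
the perfect closure.  That field has the same Galois group and the same square
classes as $F$, so the condition holds over $F$.
\end{proof}

The factor $6$ in the following statement comes from the normalization of $q$
in~\cite{helenius}.

\begin{cor}\label{cvalues}
Let $c\in F^\times$.  The form $q$ takes a value in $6cF^{\times2}$ if and only if
$r_2(V)$ becomes a symbol over $F(\sqrt c)$.  If $q$ represents a given nonzero
square class of $F$ over an extension of odd degree, then it does so over $F$.
\end{cor}
\begin{proof}
If $F$ is finite, then $V$ is split, and
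$q(x_{\beta_1}+x_{\beta_2}+x_{\beta_3}+tx_{\beta_4})=\pm24t$ takes all values.  So
assume that $F$ is infinite, and put $K=F(\sqrt c)$.  By Theorem~\ref{tmain} and
Corollary~\ref{csr}, it is enough to show that $q$ takes a value in
$6cF^{\times2}$ exactly when $V_K$ has a strictly regular element.

By \cite{helenius}, \S4, every $x$ with $q(x)\ne0$ is a sum $u+v$ of two strictly
regular elements over $\Fa$, and every such sum satisfies
\[
q(x)=6\gen{v,u}^2,\qquad xxx=3\gen{v,u}(u-v).
\]
If $x\in V$ and $q(x)\in6cF^{\times2}$, these formulas show that $u$ and $v$ are
defined over~$K$.

Conversely, suppose that $X_7(K)\ne\emptyset$, so that $X_7$ is rational over $K$.
If $K=F$, choose strictly regular $u,v$ with $\gen{v,u}\ne0$.  If $K\ne F$, then
the $F$-points of the Weil restriction of $(X_7)_K$ are dense, so we can choose a
strictly regular $u\in V_K$ whose conjugate $v$ satisfies $\gen{v,u}\ne0$.  In
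both cases $u+v\in V$ and $\gen{v,u}\in\sqrt c\,F^\times$.
\end{proof}

Springer's theorem thus holds for the nonzero values of $q$, taken modulo squares.
It fails for the value $0$.

\begin{prop}\label{pcubic}
There is a triple system over a field of characteristic $0$ whose quartic form is
anisotropic but has a nontrivial zero over a cubic extension.
\end{prop}
\begin{proof}
Over $\C$, let $U$ be an open subset of a representation of $E_7$ such that
$U\to U/E_7$ is a torsor from which every $E_7$-torsor over every extension field
of $\C$ is obtained by specialization (\cite{GMS}, Part~I, \S5).  Let $Z$ be the
variety of unordered triples of distinct points of $E_7/P_1$.  Put
$Y=(U\times Z)/E_7$, a smooth irreducible variety.  Let $V$ be the triple system
over $F=\C(Y)$ defined by the torsor $U\times Z\to Y$.  By construction, its
variety $X_1$ has an \'etale subscheme of degree~$3$.

Let $V'$ be any triple system over a field $k\supseteq\C$ whose variety $X_1$ has
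an \'etale subscheme of degree $3$.  Then $V'$ is the fiber of our family at a
$k$-point of $Y$.  Since $Y$ is smooth and flag varieties are projective,
rational points specialize, and so $\Theta(V)\subseteq\Theta(V')$.

We apply this to two systems.  The first comes from an anisotropic
$12$-dimensional form in $I^3$.  It has $\Theta(V')=\{1\}$, and its variety $X_1$
has infinitely many rational points.  The second is $V(J)$, where $J$ is a
division algebra given by the first Tits construction.  It has
$\Theta(V')=\{7\}$ and is split by a cubic field, so its variety $X_1$ has a
closed point of degree $3$.

It follows that $\Theta(V)=\emptyset$.  The subscheme of degree $3$ over $F$ is
then a single closed point, and $\Aut(V)$ is isotropic over its residue field.
Now apply Theorem~\ref{tzero}.
\end{proof}

\section{Other groups}\label{secother}

For a general projective homogeneous variety, a zero-cycle of degree $1$ does not
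guarantee a rational point (\cite{parimala}).  Theorem~\ref{tspringer} completes
the picture for strongly inner groups, that is, for the twists of split simply
connected groups by cocycles with values in those groups.

\begin{thm}\label{tall}
Let $G$ be a strongly inner absolutely almost simple group over $F$, not of type
$E_8$.  Every flag variety of $G$ with a zero-cycle of degree $1$ has an
$F$-point.  In type $E_8$ this statement is false.
\end{thm}
\begin{proof}
In types $A$ and $C$ the group is split.  In types $B$ and $D$ it is the spin
group of a quadratic form, and Springer's theorem applies.  In types $G_2$, $F_4$
and $E_6$ the group comes from an octonion or Albert algebra, and each flag
variety has a point exactly when certain of the invariants $f_3$, $f_5$, $g_3$
vanish (\cite{tits66}; \cite{KMRT}, \S\S33,40).  By restriction and
corestriction, these conditions descend from extensions of coprime degrees.  Type
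$E_7$ is Theorem~\ref{tspringer}.

For $E_8$ we use an instance of Tits's construction, which may well be known to
specialists.  Over $\C$, consider the nontoral subgroups $(\Z/2)^3\subset G_2$
and $(\Z/3)^3\subset F_4$, and let $A\cong(\Z/6)^3$ be their product in
$G_2\times F_4\subset E_8$.  We have
$\Lie(E_8)=\g_2\oplus\mathfrak f_4\oplus(\C^7\otimes\C^{26})$.  The first factor
of $A$ fixes no nonzero vector in $\g_2$ or $\C^7$, and the second fixes none in
$\mathfrak f_4$.  So $A$ centralizes no nontrivial torus, and therefore lies in
no proper parabolic subgroup.

Let $F=\C((x))((y))((z))$, and let $F'$ be obtained by adjoining sixth roots of
$x,y,z$.  Identify the Galois group of $F'/F$ with $A$, and let $G$ be the
resulting twist of $E_8$.  An $F$-point of the variety $X_8$ of $G$ is an
$A$-equivariant $F'$-point of $E_8/P_8$.  It would specialize to a complex point
fixed by $A$.  Hence $X_8(F)=\emptyset$.

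On the other hand, $G$ contains the split group $G_2$ over the subfield of degree
$8$ in $F'$, and it contains the split group $F_4$ over the subfield of degree
$27$.  A long root $\SL_2$ of either group is a root $\SL_2$ of $E_8$, and its
coroot defines a parabolic subgroup of type $8$.  Thus $X_8$ has points over both
fields, and so it has a zero-cycle of degree $1$.
\end{proof}

\end{document}
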